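# Surface-Order Large Deviations and the Activity Phase Transition for Kinetically Constrained Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the East and one-spin facilitated Fredrickson–Andersen models in a box of side $N$ in $\mathbb Z^d$, at any density, observed for a time $T_N\gg N$. We prove a large deviation principle with speed $T_NN^{d-1}$ for the time-averaged vacancy profile, in the weak topology and in $L^1$, jointly with the number of spin flips. The rate function is an anisotropic total variation built from a dynamical surface tension. It follows that the dynamical free energy has a finite-size scaling limit, with a first-order transition located by the Cheeger constant of the box. In dimension one this proves a conjecture of Bodineau and Toninelli. In higher dimensions it gives a Wulff construction for the coexistence of active and frozen phases, which we solve for the planar Fredrickson–Andersen model.

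## 1. Introduction

This paper concerns the long-time large deviations of two basic models of glassy dynamics, the East model [18] and the one-spin facilitated Fredrickson–Andersen model (FA-1f) [16]. In both, each site of a lattice is vacant or occupied, and is resampled at rate one provided that a suitable neighbour is vacant. The equilibrium is a product measure, so there is no static phase transition. There is, however, a transition in the space of trajectories. Garrahan et al. [17] weighted each trajectory by $e^{-sK}$, where the *activity* $K$ is the number of flips. They showed that the infinite-volume free energy has a kink at $s=0$, where an active phase meets a frozen one. There are two reasons to study this kink in a finite box.

(a) **To locate the transition.** In a box of side $N$ the transition moves to a small positive value of $s$. This value is what numerical studies measure [3, 6, 9, 20].

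(b) **To describe coexistence.** When the activity is atypically low, one wants to know which part of the box freezes, and at what cost.

The closest rigorous work is by Bodineau and Toninelli [7]. In dimension one they took $s=\alpha/N$ and considered

$$\varphi(\alpha)=\limsup_{N\to\infty}\lim_{T\to\infty}\frac1T\log\mathbb E\,e^{-\alpha K/N}.$$

They proved that $\varphi(\alpha)=-\alpha A$ for $\alpha<\alpha_0$ and $\varphi(\alpha)=-\Sigma$ for $\alpha>\alpha_1$, for some $0<\alpha_0\le\alpha_1$. Here $A$ is the mean activity per site and $\Sigma>0$ is an interface energy. They conjectured that the two regimes meet at the single point $\Sigma/A$. They also gave non-matching bounds on the probability of a reduced activity, and showed that in higher dimensions its order depends on the boundary condition. We know of no later proof of the conjecture, and of no sharp result for $d\ge2$.

We prove the conjecture (Corollary 3.5) as a case of a large deviation principle (LDP) valid in every dimension (Theorems 3.2 and 3.3).

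Our starting point is the work of Bhamidi, Budhiraja and Ray [4] on networks whose edges are independent, rapidly flipping two-state chains. They take the time-averaged profile as the state of the system and let the time horizon grow with its size. Holding one chain, with flip rates $q$ and $p$, at occupation level $v$ then costs

$$\big(\sqrt{q(1-v)}-\sqrt{pv}\big)^2 \tag{1.1}$$

per unit time. They prove an LDP with this Donsker–Varadhan [14] cost in a weak topology, and then lift it to a stronger metric.

We follow the same plan, and use the fact that (1.1) is the quadratic form of a rank-one projection. A kinetic constraint multiplies this projection by a second one. The product vanishes both in equilibrium and in the fully occupied state, so the volume-order cost can be avoided, and what remains is a surface energy.

### 1.1. Organization of the paper

Section 2 defines the models and the surface tension. Section 3 states the results and ends with a guide to the proofs, which occupy Sections 4–8.

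## 2. Setting

Fix $d\ge1$ and $q\in(0,1)$, and put $p=1-q$, $\Lambda_N=\{1,\dots,N\}^d$ and $D=[0,1]^d$. A configuration is an element $\eta\in\{0,1\}^{\Lambda_N}$, where $\eta_x=1$ means that $x$ is **vacant**. The following assumption is in force throughout.

**Assumption 2.1.**

(a) The set $U$ satisfies $\{-e_1,\dots,-e_d\}\subseteq U\subseteq\{\pm e_1,\dots,\pm e_d\}$.

(b) The exterior faces $\{x_j=0\}$ of $\Lambda_N$ are vacant. Each exterior face $\{x_j=N+1\}$ is either entirely vacant or entirely occupied, independently of $N$.

(c) The time horizon satisfies $T_N/N\to\infty$. The initial configuration is arbitrary.

We record the boundary condition in the open set $O=\prod_j(-\infty,b_j)$, where $b_j=\infty$ if the face $\{x_j=N+1\}$ is vacant and $b_j=1$ otherwise.

**Definition 2.2 (Dynamics).** Let $c_x(\eta)=1-\prod_{z\in U}(1-\eta_{x+z})$, and let $c_x^N$ be this function with the boundary condition inserted. Each $x\in\Lambda_N$ has a Poisson clock of rate one. If $c_x^N=1$ when it rings, then $\eta_x$ is set to $1$ with probability $q$ and to $0$ otherwise.

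The smallest choice of $U$ gives the East model and the largest gives FA-1f. The process is reversible for the product Bernoulli$(q)$ measure $\mu$. The equilibrium flip rate of a bulk site is

$$A=2pq\,(1-p^{|U|}).$$

Let $K_N$ be the number of flips during $[0,T_N]$. Define the vacancy profile and its time average by

$$\pi_N(\eta)(\xi)=\eta_{\lceil N\xi\rceil},\qquad M_N=\frac1{T_N}\int_0^{T_N}\pi_N(\eta(t))\,dt,\qquad \xi\in D.$$

We write $s_N=T_NN^{d-1}$.

We next put the cost (1.1) in operator form. In $\mathbb R^2$, with basis $|0\rangle,|1\rangle$, define the inactive and active vectors and two projections:

$$\mathsf i=|0\rangle,\qquad \mathsf a=\sqrt p\,|0\rangle+\sqrt q\,|1\rangle,\qquad n=1-|\mathsf i\rangle\langle\mathsf i|,\qquad P=1-|\mathsf a\rangle\langle\mathsf a|.$$

Then $\langle\mathsf a,n\mathsf a\rangle=\langle\mathsf i,P\mathsf i\rangle=q$, and (1.1) is the quadratic form of $P$ at $\sqrt{1-v}\,|0\rangle+\sqrt v\,|1\rangle$. Let $n_x,P_x$ act on the tensor factor at $x$, and regard functions of $\eta$ as diagonal matrices. If $\mathcal L_N$ is the generator, then

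$$H_N:=-\mu^{1/2}\mathcal L_N\mu^{-1/2}=\sum_{x\in\Lambda_N}c^N_xP_x.$$

Since $P_x$ commutes with $c_x$, we have for $z\in U$

$$n_{x+z}P_x\le c_xP_x,\qquad c_xP_x\le P_x,\qquad c_xP_x\le\sum_{z'\in U}n_{x+z'}. \tag{2.1}$$

A *state* $\rho$ is a consistent family of density matrices (nonnegative, with trace one) on the finite subsets of $\mathbb Z^d$. We write $\rho(X)$ for the expectation of a local operator $X$. For $E\subseteq\mathbb R^d$, let $\omega_E$ be the product state equal to $\mathsf i$ at the sites in $E$ and to $\mathsf a$ elsewhere. For bounded $F\subset\mathbb R^d$, define the energy of $\rho$ and its deviation from $\omega_E$ by

$$\mathcal E(\rho;F)=\sum_{x\in F}\rho(c_xP_x),\qquad \Delta(\rho,E;F)=\sum_{x\in F\cap E}\rho(n_x)+\sum_{x\in F\setminus E}\rho(P_x),$$

where the sums run over lattice sites. On a finite set $B$, the state $\rho$ gives weight at least $1-\Delta(\rho,E;B)$ to the vector that defines $\omega_E$. Hence, for $X$ acting on $B$,

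$$|\rho(X)-\omega_E(X)|\le2\|X\|\,\Delta(\rho,E;B)^{1/2}. \tag{2.2}$$

**Definition 2.3 (Surface tension).** For a unit vector $\nu$, let $S_\nu=\{\xi:\xi\cdot\nu<0\}$. A *$\nu$-cube* is a closed unit cube centred at $0$ with a face normal to $\nu$. Put

$$\tau(\nu)=\inf\ \liminf_{k\to\infty}L_k^{1-d}\,\mathcal E(\rho_k;L_kQ).$$

The infimum is over $\nu$-cubes $Q$, sequences $L_k\to\infty$, and states $\rho_k$ with $\Delta(\rho_k,S_\nu;L_kQ)=o(L_k^d)$. We call such sequences *admissible*, and we extend $\tau$ to $\mathbb R^d$ by positive homogeneity.

## 3. Main Results

A sequence of random variables satisfies the LDP with speed $s_N$ and rate function $\mathcal J$ if $\mathcal J$ has compact sub-level sets and the usual upper and lower bounds hold for closed and open sets [13].

Let $\gamma$ be the infimum over $\ell$ of the spectral gap of the one-dimensional East model on $\ell$ sites with a vacant boundary site. It is known that $\gamma>0$ for every $q\in(0,1)$ [1, 8].

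**Proposition 3.1.** *The function $\tau$ is convex, and*

$$\gamma q^2\max_{z\in U}(z\cdot\nu)_+\le\tau(\nu)\le q^2\sum_{z\in U}(z\cdot\nu)_+ .$$

For $u\in BV(\mathbb R^d)$ vanishing outside $D$, and for $I\subseteq D$ of finite perimeter, put

$$\mathrm{TV}_\tau(u)=\int_O\tau\Big(-\frac{dDu}{d|Du|}\Big)\,d|Du|,\qquad \mathrm{Per}_\tau(I)=\mathrm{TV}_\tau(\mathbf 1_I).$$

Thus $\mathrm{Per}_\tau(I)$ is the integral of $\tau$, evaluated at the outer normal, over the reduced boundary $\partial^*I$. Contact with a vacant face is charged, and contact with an occupied face is free.

### 3.1. Large deviation principle in the weak topology

Let $\mathcal M$ be the set of measurable $m:D\to[0,1]$, with the weak topology of $L^2(D)$. It is compact. Define

$$\mathcal J(m)=\begin{cases}\mathrm{TV}_\tau(u)&\text{if }m=q(1-u)\text{ with }0\le u\le1\text{ and }u\mathbf 1_D\in BV(\mathbb R^d),\\ \infty&\text{otherwise.}\end{cases}$$

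One should read $u(\xi)$ as the fraction of time that the point $\xi$ spends frozen.

**Theorem 3.2.** *The sequence $M_N$ satisfies the LDP in $\mathcal M$ with speed $s_N$ and rate function $\mathcal J$.*

### 3.2. Large deviation principle in $L^1$

**Theorem 3.3.** *The pair $\big(M_N,\ K_N/(T_NN^d)\big)$ satisfies the LDP in $L^1(D)\times\mathbb R$ with speed $s_N$. The rate function at $(m,k)$ equals $\mathcal J(m)$ if $m\in\mathcal M$ and $k=(A/q)\int m$, and is infinite otherwise.*

### 3.3. Applications to rare event asymptotics

The *Cheeger constant* of the box is

$$h=\inf\{\mathrm{Per}_\tau(I)/|I|:\ I\subseteq D,\ |I|>0\}.$$

**Theorem 3.4.** *For every $\alpha\in\mathbb R$,*

$$\varphi(\alpha):=\lim_{N\to\infty}\frac1{s_N}\log\mathbb E\,e^{-\alpha K_N/N}=-\min_{I\subseteq D}\big\{\alpha A(1-|I|)+\mathrm{Per}_\tau(I)\big\}. \tag{3.1}$$

*Moreover, the following hold.*

*(a) The constant $h$ is positive and is attained by a set $I_*$. With $\alpha_c=h/A$, we have $\varphi(\alpha)=-\alpha A$ if and only if $\alpha\le\alpha_c$. The slope of $\varphi$ jumps by at least $A|I_*|$ at $\alpha_c$.*

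*(b) The normalized activity $K_N/(AT_NN^d)$ satisfies the LDP with speed $s_N$ and rate function $j(k)=\inf\{\mathcal J(m):\int m=qk\}$. For $1-|I_*|\le k\le1$ we have $j(k)=h(1-k)$.*

*(c) Under the path measure tilted by $e^{-\alpha K_N/N}$, the $L^1$ distance from $M_N$ to the set of minimizers of $(\alpha A/q)\int m+\mathcal J(m)$ tends to zero in probability. For $\alpha<\alpha_c$ the only minimizer is $m\equiv q$.*

Since $T_N$ may grow arbitrarily fast, (3.1) also holds when the limit $T\to\infty$ is taken first.

**Corollary 3.5 (The Bodineau–Toninelli conjecture).** *Let $d=1$. Put $\Sigma=\tau(-1)+\tau(1)$ if both boundary sites are vacant, and $\Sigma=\tau(-1)$ otherwise. Then $\Sigma>0$ and*

$$\varphi(\alpha)=-\min\{\alpha A,\Sigma\}\quad(\alpha\in\mathbb R),\qquad j(k)=\Sigma(1-k)\quad(0\le k\le1).$$

*Under the tilted measure, $M_N\to q$ in $L^1$ if $\alpha<\Sigma/A$, and $M_N\to0$ in $L^1$ if $\alpha>\Sigma/A$, in probability.*

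In the plane the answer involves the Wulff shape $W=\{\xi:\xi\cdot\nu\le\tau(\nu)\text{ for all }\nu\}$.

**Corollary 3.6.** *Consider FA-1f with $d=2$ and all faces vacant, and let $w=2\tau(e_1)$. Then $h=w+\sqrt{|W|}$ and*

$$\varphi(\alpha)=-2w+\frac{w^2-|W|}{\alpha A}\qquad\text{for }\alpha\ge\alpha_c.$$

*For such $\alpha$, an optimal frozen region is the square with its corners rounded by the four quarters of $(\alpha A)^{-1}W$.*

**Remark 3.7.** Assumption 2.1(c) cannot be weakened. Vacancies spread at a bounded speed. So if $T_N=O(N)$ and the box starts fully occupied, $M_N$ does not converge to $q$, the only zero of $\mathcal J$.

**Remark 3.8.** Bodineau and Toninelli [7] already used the Donsker–Varadhan formula and an interface energy. The new steps here are a comparison of the two projections along oriented paths, which gives compactness in $BV$, and a gluing construction for density matrices. The outline resembles the $L^1$ theory of equilibrium phase coexistence [5, 10]. We borrow the IMS localization formula [12], De Giorgi's slicing argument, and the blow-up method of Fonseca and Müller [15]. The geometric problem in Corollary 3.6 is classical; see [22].

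We do not treat cooperative constraints, boundaries with $o(N^{d-1})$ vacancies, or the lower-order corrections predicted in [6].

### 3.4. Organization of proofs

Section 4 constructs low-energy states and proves Proposition 3.1. Section 5 proves Theorem 3.2, and its main step is Proposition 5.1. Section 6 lifts the LDP to $L^1$. Section 7 proves the results of Section 3.3, and Section 8 contains two auxiliary lemmas. Standard facts on $BV$ functions are taken from [2, 19]. Constants $C$ do not depend on $N$.

## 4. The surface tension

**Lemma 4.1.** *If $x_0,\dots,x_\ell$ are distinct sites with $x_{k-1}-x_k\in U$, then*

$$n_{x_0}P_{x_\ell}\le\gamma^{-1}\sum_{k=1}^\ell n_{x_{k-1}}P_{x_k}.$$

*Proof.* Both sides commute with $n_{x_0}$, and the inequality is trivial where $n_{x_0}=0$. Where $n_{x_0}=1$, the sum is the symmetrized East generator on $x_1,\dots,x_\ell$ with a vacant boundary site. Its kernel is spanned by $\mathsf a^{\otimes\ell}$, so it is at least $\gamma(1-|\mathsf a\rangle\langle\mathsf a|^{\otimes\ell})\ge\gamma P_{x_\ell}$. ∎

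*Proof of the bounds in Proposition 3.1.* Let $|\nu|=1$. For the upper bound take $\rho_k=\omega_{S_\nu}$. Its energy at $x$ is at most $q^2$ times the number of $z\in U$ with $x\in S_\nu$ and $x+z\notin S_\nu$. For each $z$ there are $(z\cdot\nu)_+L^{d-1}+o(L^{d-1})$ such sites $x$ in $LQ$.

For the lower bound, take an admissible sequence and $z\in U$ with $z\cdot\nu>0$. Let $\ell=\lfloor tL_k\rfloor$ with $t$ small. Consider the sites $y\in S_\nu$ such that $y+\ell z\notin S_\nu$ and both points lie in $L_kQ$. Their number is $L_k^d\big(t\,z\cdot\nu+O(t^2)+o(1)\big)$. By (2.2) and the Cauchy–Schwarz inequality, the average of $\rho_k(n_{y+\ell z}P_y)$ over these sites tends to $q^2$. By Lemma 4.1 and (2.1), the sum of the same terms is at most $\gamma^{-1}\ell\,\mathcal E(\rho_k;L_kQ)$. Let $k\to\infty$ and then $t\to0$. ∎

For $E$ of finite perimeter and $F$ closed, write $\mathrm{Per}_\tau(E;F)$ for the integral of $\tau(\nu_E)$ over $\partial^*E\cap F$.

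**Lemma 4.2.** *Let $E$ be a bounded polyhedron, $F$ a compact set, and $\varepsilon>0$. There are states $\rho_N$ with*

$$\limsup_{N\to\infty} N^{1-d}\mathcal E(\rho_N;NF)\le\mathrm{Per}_\tau(E;F)+\varepsilon$$

*that coincide with $\omega_{NE}$ at all sites farther than a fixed distance from $\partial(NE)$.*

*Proof. Step 1: cells.* Fix $\nu$ and $\delta\in(0,1/2)$, and take an admissible sequence whose normalized energies are at most $\tau(\nu)+\delta$. The *rim* of a cube is the set of its sites within distance $2$ of its boundary. Averaged over $L\in[(1-\delta)L_k,L_k]$, the deviation $\Delta(\rho_k,S_\nu;\cdot)$ on the rim of $LQ$ is $o(L_k^d)/(\delta L_k)$.

Hence there are arbitrarily large $L$, and states $\rho$, such that the deviation of $\rho$ on the rim of $LQ$ is at most $\delta L^{d-1}$ and

$$\mathcal E(\rho;LQ)\le(\tau(\nu)+C\delta)L^{d-1}.$$

We call the restriction of $\rho$ to $LQ$ a *cell*.

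*Step 2: tiling.* On each face of $NE$, place lattice translates of a cell for its outer normal. Their centres are chosen within distance $\sqrt d$ of a square grid of mesh $L+2\sqrt d+4$ in the face. Discard the cells that come within distance $2$ of another face or of a cell of another face, or that overhang their own face. With $L$ fixed, this leaves an area $o(N^{d-1})$ uncovered. Let $\rho_N$ be the tensor product of the remaining cells with $\omega_{NE}$ on all other sites.

We sort the terms $\rho_N(c_xP_x)$ into three classes.

- Suppose that $x$ and $x+U$ lie in one cell. These terms contribute at most $(\tau(\nu)+C\delta)L^{d-1}$ per cell.
- Suppose that they do not, and that $x$ is farther than $\sqrt d+2$ from $\partial(NE)$. By (2.1), the term is at most $\rho_N(P_x)$ if $x\notin NE$, and at most $\sum_z\rho_N(n_{x+z})$ if $x\in NE$. Only rim sites contribute to these bounds, so the total is at most $C\delta L^{d-1}$ per cell.
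- Every remaining term is at most one. There are $O(L^{d-2})$ of them per cell, and $o(N^{d-1})$ others. For $d=1$ there are none once $L$ is large.

Since $F$ is closed, the number of cells of a face $G$ of $E$ that come within distance $2$ of $NF$ is at most $(\mathcal H^{d-1}(G\cap F)+o(1))(N/L)^{d-1}$. Take $\delta$ small and $L$ large. ∎

*Proof of convexity in Proposition 3.1.* It suffices to show that $\tau(\nu_1+\nu_2)\le\tau(\nu_1)+\tau(\nu_2)$. For collinear vectors this follows from $\tau\ge0$. Otherwise, scale so that $\nu=\nu_1+\nu_2$ is a unit vector, and fix a $\nu$-cube $Q$.

Approximate $S_\nu$ near $Q$ by polyhedra $E_k$ whose boundaries are periodic staircases of mesh $1/k$, with outer normals proportional to $\nu_1$ and $\nu_2$. Then

$$|(E_k\triangle S_\nu)\cap Q|\to0,\qquad \mathrm{Per}_\tau(E_k;Q)\to\tau(\nu_1)+\tau(\nu_2).$$

Lemma 4.2 and a diagonal argument give an admissible sequence for $\nu$ whose limiting energy is at most $\tau(\nu_1)+\tau(\nu_2)$. ∎

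In particular, $\tau$ is continuous.

## 5. LDP under the weak topology

We metrize $\mathcal M$ by $\mathsf d(m,m')=\sum_{k\ge1}2^{-k}|\int\phi_k(m-m')|$, where $(\phi_k)$ is dense in the unit ball of $C(D)$. A single flip moves $\pi_N$ by at most $N^{-d}$ in this metric.

### 5.1. Compactness of level sets

Let $u\ge0$ be a $BV$ function vanishing outside $D$. The positive and negative parts of the measure $\partial_ju$ have equal mass, and the positive part is carried by $O$. Proposition 3.1, with $z=-e_j$, therefore gives

$$|Du|(\mathbb R^d)\le\frac{2d}{\gamma q^2}\,\mathrm{TV}_\tau(u). \tag{5.1}$$

Since $\tau$ is convex and positively homogeneous, $\mathrm{TV}_\tau$ is convex and lower semicontinuous in $L^1$ [2, Theorem 2.38]. So $\mathcal J$ is convex, and its sub-level sets are compact in $L^1$, hence also in $\mathcal M$. For $0\le u\le1$ we also have the coarea formula

$$\mathrm{TV}_\tau(u)=\int_0^1\mathrm{Per}_\tau(\{u>t\})\,dt. \tag{5.2}$$

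### 5.2. Variational representation

For a function $V$ on configurations, let $\lambda_N(V)=\max_{\|\psi\|=1}\langle\psi,(V-H_N)\psi\rangle$. The off-diagonal entries of $H_N$ are nonpositive, so the maximum is attained at some $\psi\ge0$.

By the Feynman–Kac formula, $\mathbb E_\mu\exp\int_0^tV(\eta(s))ds=\langle\sqrt\mu,e^{t(V-H_N)}\sqrt\mu\rangle$. Since $\min\mu\ge e^{-CN^d}$, we obtain

$$\mathbb E_\mu\, e^{\int_0^tV}\ge e^{t\lambda_N(V)-CN^d},\qquad \sup_\eta\mathbb E_\eta\, e^{\int_0^tV}\le e^{t\lambda_N(V)+CN^d}. \tag{5.3}$$

By Assumption 2.1(c), $N^d=o(s_N)$.

### 5.3. Characterization of the limit points

For a local function $f$, let $f_x$ be its translate to $x$. Let $f(\mathsf a)$ and $f(\mathsf i)$ be its means in the all-active and all-inactive product states.

**Proposition 5.1.** *Suppose that $|V_N|\le CN^{d-1}$. Every subsequence has a further subsequence along which there are states $\rho_N$, and a set $I\subseteq D$ of finite perimeter, such that:*

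*(i) for each local $f$, the function $\xi\mapsto\rho_N(f_{\lceil N\xi\rceil})$ converges in $L^1(D)$ to $f(\mathsf i)\mathbf 1_I+f(\mathsf a)\mathbf 1_{D\setminus I}$;*

*(ii) $\lambda_N(V_N)\le\rho_N(V_N)-N^{d-1}\big(\mathrm{Per}_\tau(I)-o(1)\big)$.*

*Proof. Step 1: localization.* Given $\delta>0$, choose finitely many Lipschitz functions $g_k$ on $\mathcal M$ with $\sum_kg_k^2=1$, each with support of diameter at most $\delta$. Regard them as functions of $\eta$ through $\pi_N$. For a maximizer $\psi\ge0$ in $\lambda_N(V_N)$,

$$\sum_k\langle g_k\psi,H_Ng_k\psi\rangle-\langle\psi,H_N\psi\rangle=\frac12\sum_{\eta\ne\eta'}|H_N(\eta,\eta')|\,\psi(\eta)\psi(\eta')\sum_k\big(g_k(\eta)-g_k(\eta')\big)^2.$$

The right side is at most $C_\delta N^d\cdot N^{-2d}$. Since $V_N$ is diagonal, one of the normalized vectors $g_k\psi$ is optimal up to $C_\delta N^{-d}$.

Letting $\delta\to0$ slowly, we get unit vectors $\psi_N$ with

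$$\lambda_N(V_N)\le\langle\psi_N,(V_N-H_N)\psi_N\rangle+o(1), \tag{5.4}$$

such that $\pi_N$ ranges over a set of diameter $o(1)$ on the support of $\psi_N$. Testing $\lambda_N(V_N)$ with $\mathsf a^{\otimes\Lambda_N}$ shows that

$$E_N:=\langle\psi_N,H_N\psi_N\rangle\le CN^{d-1}.$$

Let $\rho_N$ be the state given by $\psi_N$ on $\Lambda_N$ and by $\mathsf a$ at every other site.

*Step 2: two phases.* Pass to a subsequence along which the one-site density matrix of $\rho_N$ at $\lceil N\xi\rceil$ converges weak-$*$ in $L^\infty(\mathbb R^d)$ to a field of density matrices $r(\xi)$. Put $v=\operatorname{Tr}(rn)$ and $w=\operatorname{Tr}(rP)$. Outside $D$ we have $v=q$ and $w=0$.

For each $j$ we have $\sum_y\rho_N(n_{y-e_j}P_y)\le E_N$. Indeed, the terms with $y\notin\Lambda_N$ vanish, and $n_{y-e_j}\le c_y^N$ for $y\in\Lambda_N$ because the lower faces are vacant. Given $z\in\mathbb N^d$, apply Lemma 4.1 to all translates of one monotone path from $0$ to $z$. This gives

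$$\sum_y\rho_N(n_{y-z}P_y)\le\gamma^{-1}|z|_1E_N. \tag{5.5}$$

Let $\kappa\ge0$ be continuous with compact support in $(0,\infty)^d$, and put $X_y=N^{-d}\sum_z\kappa(z/N)n_{y-z}$. By Step 1 inside $\Lambda_N$, and by the law of large numbers outside it,

$$\sup_{y\in\Lambda_N}\rho_N\Big(\big(X_y-(\kappa*v)(y/N)\big)^2\Big)\to0.$$

By the Cauchy–Schwarz inequality, $N^{-d}\sum_y\rho_N(X_yP_y)\to\int(\kappa*v)w$. By (5.5), this limit is at most $C\int\kappa(z)|z|_1dz$. The kernel $\kappa$ is arbitrary and translations are continuous in $L^1$, so

$$\int v(\xi-z)\,w(\xi)\,d\xi\le C|z|_1\qquad\text{for all }z\in[0,\infty)^d. \tag{5.6}$$

Taking $z=0$ gives $vw=0$ almost everywhere. Let $I=\{w>0\}$. On $I$ we have $v=0$, which forces $r=|\mathsf i\rangle\langle\mathsf i|$ and $w=q$. Off $I$ we have $w=0$, which forces $r=|\mathsf a\rangle\langle\mathsf a|$ and $v=q$. Now (5.6) reads $q^2|I\setminus(I+z)|\le C|z|_1$. Since $|I\triangle(I+z)|=2|I\setminus(I+z)|$, the set $I$ has finite perimeter.

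By weak convergence,

$$\int_I\rho_N(n_{\lceil N\xi\rceil})\,d\xi+\int_{D\setminus I}\rho_N(P_{\lceil N\xi\rceil})\,d\xi\to0.$$

The same holds after shifting the sites by any fixed lattice vector. Together with (2.2), this proves (i).

*Step 3: blow-up.* Along a further subsequence, the measures

$$\mathsf e_N=N^{1-d}\sum_{x\in\Lambda_N}\rho_N(c_x^NP_x)\,\delta_{x/N}$$

converge weakly to a finite measure $\mathsf e$. Let $\theta$ be the density of the absolutely continuous part of $\mathsf e$ with respect to $\mathcal H^{d-1}$ on $\partial^*I$.

Take $\xi\in\partial^*I\cap O$, with outer normal $\nu$, and a $\nu$-cube $Q$. For $\mathcal H^{d-1}$-almost every such $\xi$, De Giorgi's structure theorem and differentiation of measures give, as $t\to0$,

$$t^{1-d}\,\mathsf e(\xi+tQ)\to\theta(\xi),\qquad t^{-d}\big|(I\triangle(\xi+S_\nu))\cap(\xi+tQ)\big|\to0.$$

For small $t$ the cube $Q_t=\xi+tQ$ lies in $O$. For large $N$, no site of $NQ_t\cap\Lambda_N$ is then adjacent to an occupied face, so $c_x\le c_x^N$ at these sites. Sites outside $\Lambda_N$ carry no energy. Therefore

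$$\limsup_N N^{1-d}\mathcal E(\rho_N;NQ_t)\le\mathsf e(Q_t),$$

$$\lim_N N^{-d}\Delta\big(\rho_N,N\xi+S_\nu;NQ_t\big)=q\,\big|(I\triangle(\xi+S_\nu))\cap Q_t\big|.$$

Choose $t_k\to0$, and then $N_k$ large. Translate $\rho_{N_k}$ by a lattice point nearest to $N_k\xi$, and take $L_k=t_kN_k-2\sqrt d$. This is an admissible sequence, so $\tau(\nu)\le\theta(\xi)$.

It follows that $\lim N^{1-d}E_N=\mathsf e(D)\ge\mathrm{Per}_\tau(I)$. With (5.4), this proves (ii). ∎

### 5.4. Proof of the upper bound

For $\phi\in C(D)$, take $V_N=N^{d-1}\int\phi\,\pi_N$. Proposition 5.1 with $f=\eta_0$, and (5.3), give

$$\limsup_{N\to\infty}\frac1{s_N}\log\mathbb E\,e^{s_N\int\phi M_N}\le\sup_I\Big\{q\int_{D\setminus I}\phi-\mathrm{Per}_\tau(I)\Big\}\le\sup_{m\in\mathcal M}\Big\{\int\phi m-\mathcal J(m)\Big\}.$$

The space $\mathcal M$ is compact, and $\mathcal J$ is convex and lower semicontinuous. The upper bound follows from Chebyshev's inequality and convex duality [13, Theorem 4.5.3 and Lemma 4.5.8]. ∎

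### 5.5. Proof of the lower bound

For $I\subseteq D$, put $g_I(\eta)=\mathsf d(\pi_N(\eta),q\mathbf 1_{D\setminus I})$.

**Lemma 5.2.** *If $I$ has finite perimeter, there are unit vectors $\psi_N$ with*

$$\limsup_N N^{1-d}\langle\psi_N,H_N\psi_N\rangle\le\mathrm{Per}_\tau(I),\qquad\langle\psi_N,g_I\psi_N\rangle\to0.$$

*Proof.* Let $\Phi_\delta$ act on coordinate $j$ by $\xi_j\mapsto\delta+(1-2\delta)\xi_j$ if $b_j=\infty$, and by $\xi_j\mapsto\delta+\xi_j$ if $b_j=1$. The set $\Phi_\delta I$ stays away from the vacant faces, and $\Phi_\delta$ maps the occupied faces outside $D$. Since $\tau$ is continuous,

$$\limsup_{\delta\to0}\mathrm{Per}_\tau(\Phi_\delta I;D)\le\mathrm{Per}_\tau(I).$$

Approximate $\Phi_\delta I$ in volume and in Euclidean perimeter by polyhedra contained in its $\delta/2$-neighbourhood [19, Chapter 13]. Reshetnyak's continuity theorem [2, Theorem 2.39] then gives, for each $\varepsilon>0$, a polyhedron $E$ at positive distance from the vacant faces such that

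$$|(E\cap D)\triangle I|\le\varepsilon,\qquad \mathrm{Per}_\tau(E;D)\le\mathrm{Per}_\tau(I)+\varepsilon.$$

Let $\rho_N$ be given by Lemma 4.2 with $F=D$. Sites adjacent to a vacant face are in the state $\mathsf a$, and at all other sites of $\Lambda_N$ we have $c_x^N\le c_x$. Hence $\rho_N(H_N)\le\mathcal E(\rho_N;ND)$. Also $\rho_N(g_I)\le\varepsilon+o(1)$, by the law of large numbers.

Finally, let $\psi_N(\eta)=\rho_N(\eta,\eta)^{1/2}$, where we use the density matrix on $\Lambda_N$. This preserves the expectations of diagonal operators. It does not increase the energy, because $|\rho_N(\eta,\eta')|\le\psi_N(\eta)\psi_N(\eta')$ and the off-diagonal entries of $H_N$ are nonpositive. Now let $\varepsilon\to0$ slowly. ∎

Fix $\delta>0$, put $\kappa=(\mathrm{Per}_\tau(I)+1)/\delta$, and suppose that $t_N/N\to\infty$. By Lemma 5.2 and (5.3),

$$\mathbb E_\mu\exp\Big(-\kappa N^{d-1}\int_0^{t_N}g_I\Big)\ge\exp\big(-t_NN^{d-1}(\mathrm{Per}_\tau(I)+o(1))\big).$$

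Paths with $\int_0^{t_N}g_I>\delta t_N$ contribute at most $\exp(-\kappa\delta t_NN^{d-1})$, which is negligible in comparison. Thus

$$\mathbb P_\mu\Big(\int_0^{t_N}g_I\le\delta t_N\Big)\ge\exp\big(-t_NN^{d-1}(\mathrm{Per}_\tau(I)+o(1))\big). \tag{5.7}$$

Now let $m=q(1-u)$ with $\mathcal J(m)<\infty$, and fix an integer $k$. For $\theta\in(0,1)$ put $I_i=\{u>(i-\theta)/k\}$, $1\le i\le k$. Then $|u-k^{-1}\sum_i\mathbf 1_{I_i}|\le1/k$. By (5.2) we can choose $\theta$ so that $k^{-1}\sum_i\mathrm{Per}_\tau(I_i)\le\mathcal J(m)$.

Divide $[0,T_N]$ into $k$ equal blocks. By Lemma 8.1, after the first $2N$ time units of a block, the conditional law of the configuration given the past is at least $e^{-CN^d}\mu$. On the rest of the $i$th block, apply (5.7) with $I=I_i$. If all $k$ events occur, then $\mathsf d(M_N,m)\le\delta+1/k+o(1)$, because $\mathsf d$ comes from a norm. The Markov property gives

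$$\liminf_{N\to\infty}\frac1{s_N}\log\mathbb P\big(\mathsf d(M_N,m)<2\delta+1/k\big)\ge-\mathcal J(m).$$

Since $\delta$ and $k$ are arbitrary, Theorem 3.2 is proved. ∎

## 6. LDP under the $L^1$ topology

As in [4, 11], we strengthen the topology by a union bound over a family that is negligible at the speed of the LDP. For $1/\varepsilon\in\mathbb N$, let $\Pi_\varepsilon$ average a function over the cubes of the grid of mesh $\varepsilon$ in $D$. By the Poincaré inequality and (5.1),

$$\|m-\Pi_\varepsilon m\|_1\le C_0\,\varepsilon\,\mathcal J(m). \tag{6.1}$$

**Lemma 6.1.** *For every $\delta>0$,*

$$\limsup_N\frac1{s_N}\log\mathbb P\big(\|M_N-\Pi_\varepsilon M_N\|_1>\delta\big)\le-\frac{\delta}{C_0\varepsilon},$$

$$\lim_N\frac1{s_N}\log\mathbb P\Big(\Big|\frac{K_N}{T_NN^d}-\frac Aq\int M_N\Big|>\delta\Big)=-\infty.$$

*Proof.* The norm $\|M_N-\Pi_\varepsilon M_N\|_1$ is the maximum of $\int g\,(M_N-\Pi_\varepsilon M_N)$ over a family of at most $2^{(N+1/\varepsilon)^d}=e^{o(s_N)}$ functions $g$ with values $\pm1$. For any sequence $g_N$ from these families, put

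$$V_N=\frac{N^{d-1}}{C_0\varepsilon}\int g_N\,(\pi_N-\Pi_\varepsilon\pi_N).$$

For the states of Proposition 5.1, part (i) and (6.1) give $\rho_N(V_N)\le N^{d-1}(\mathrm{Per}_\tau(I)+o(1))$. So $\lambda_N(V_N)\le o(N^{d-1})$ by part (ii). The first claim follows from (5.3), Chebyshev's inequality and the union bound.

For the second claim, let $R=\sum_xc_x^N(q(1-\eta_x)+p\eta_x)\le N^d$ be the total flip rate. The exponential martingales of the counting process give

$$\mathbb P\Big(\Big|K_N-\int_0^{T_N}R\Big|>\tfrac\delta2T_NN^d\Big)\le2e^{-c_\delta T_NN^d},$$

and $T_NN^d/s_N\to\infty$. The local function

$$f=c_0\big(q(1-\eta_0)+p\eta_0\big)-\frac Aq\,\eta_0$$

satisfies $f(\mathsf a)=f(\mathsf i)=0$. Hence, for every $\kappa\in\mathbb R$, Proposition 5.1 gives $\lambda_N(V_N)\le o(N^{d-1})$ for $V_N=\kappa N^{-1}\big(R-(A/q)\sum_x\eta_x\big)$. Boundary sites contribute only $O(N^{d-2})$ here. Apply (5.3) and Chebyshev's inequality, and let $\kappa\to\pm\infty$. ∎

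*Proof of Theorem 3.3.* The maps $m\mapsto(\Pi_\varepsilon m,(A/q)\int m)$ are continuous from $\mathcal M$ to $L^1(D)\times\mathbb R$. By (6.1), they converge to $m\mapsto(m,(A/q)\int m)$ uniformly on the sub-level sets of $\mathcal J$. By Lemma 6.1, their values at $M_N$ are exponentially good approximations of the pair in the theorem. The result follows from Theorem 3.2 and the extended contraction principle [13, Theorem 4.2.23]. ∎

## 7. Proofs of the rare event results

*Proof of Theorem 3.4.* The variable $K_N$ is dominated by a Poisson variable of mean $T_NN^d$, so $s_N^{-1}\log\mathbb E e^{\beta K_N/N}$ is bounded for every $\beta$. Theorem 3.3 and Varadhan's lemma [13, Theorem 4.3.1] give

$$\varphi(\alpha)=-\min_{0\le u\le1}\Big\{\alpha A\Big(1-\int u\Big)+\mathrm{TV}_\tau(u)\Big\}.$$

By (5.2), the expression in braces is the average of its values on the level sets of $u$. This proves (3.1).

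(a) By (5.1) and the isoperimetric inequality, $\mathrm{Per}_\tau(I)\ge c|I|^{(d-1)/d}$ whenever $|I|>0$. So $h>0$, and along a minimizing sequence the volumes are bounded below. Compactness and lower semicontinuity give a minimizer $I_*$. By (3.1), $\varphi(\alpha)=-\alpha A$ if $\alpha A\le h$, while for all $\alpha$

$$\varphi(\alpha)\ge-\alpha A+(\alpha A-h)|I_*|.$$

Since $\varphi$ is convex, this proves (a).

(b) The LDP follows by contraction. By (5.2) we have $\mathrm{TV}_\tau(u)\ge h\int u$, with equality for $u=t\mathbf 1_{I_*}$ and $0\le t\le1$. This gives the formula for $j$.

(c) The upper bound in Varadhan's lemma, applied to the closed set of profiles at distance at least $\delta$ from the minimizers, shows that this set has exponentially small tilted probability. If $\alpha A<h$, the inequality $\mathrm{TV}_\tau(u)\ge h\int u$ shows that $u=0$ is the only minimizer. ∎

*Proof of Corollary 3.5.* A set $I\subseteq[0,1]$ of finite perimeter and positive measure is, up to a null set, a finite union of intervals. It has a left endpoint in $O$, and also a right endpoint in $O$ if $O=\mathbb R$. So $\mathrm{Per}_\tau(I)\ge\Sigma$, with equality for $I=[0,1]$. Also $\Sigma\ge\gamma q^2>0$.

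Hence $h=\Sigma$ and we may take $I_*=[0,1]$. The formulas follow from Theorem 3.4. For $\alpha A>\Sigma$, the inequality $\mathrm{TV}_\tau(u)\ge\Sigma\int u$ shows that $u\equiv1$ is the only minimizer. ∎

*Proof of Corollary 3.6.* By Definition 2.3, $\tau$ has the symmetries of the square lattice. Let $\alpha A\ge w+\sqrt{|W|}$ and $r=1/(\alpha A)$. Lemma 8.2 and (3.1) give

$$\varphi(\alpha)=-\frac1r-r|W|+\frac{(1-rw)^2}{r}=-2w+r\,(w^2-|W|),$$

and they identify the optimal region. This value equals $-\alpha A$ when $\alpha A=w+\sqrt{|W|}$, and is larger beyond that point. So $h=w+\sqrt{|W|}$ by Theorem 3.4(a). ∎

## 8. Auxiliary results

**Lemma 8.1.** *The transition probabilities satisfy $p_{2N}(\eta,\eta')\ge e^{-CN^d}\mu(\eta')$ for all $\eta,\eta'$.*

*Proof.* Run copies from $\eta$ and $\eta'$ with the same clocks and the same proposed values. Consider the following event: for each $k$ and each $x$ with $x_1=k$, the clock at $x$ rings during $(k-1,k]$, and all its proposals during $(k-1,k+1]$ equal $1$. This event has probability at least $c^{N^d}$ for some $c>0$.

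On this event, at time $k$ the copies agree on the layers $x_1\le k$, and layer $k$ is vacant. To see this by induction, note that layer $k-1$ stays vacant during $(k-1,k]$. So every ring in layer $k$ is effective, and the layers below $k-1$ evolve identically in the two copies.

Hence $\sum_\zeta\min\{p_N(\eta,\zeta),p_N(\eta',\zeta)\}\ge c^{N^d}$. By reversibility and the Cauchy–Schwarz inequality,

$$\frac{p_{2N}(\eta,\eta')}{\mu(\eta')}=\sum_\zeta\frac{p_N(\eta,\zeta)\,p_N(\eta',\zeta)}{\mu(\zeta)}\ge2^{-N^d}c^{2N^d}.\qquad\blacksquare$$

**Lemma 8.2.** *In the setting of Corollary 3.6, let $0<r\le(w+\sqrt{|W|})^{-1}$. Then*

$$\min_{I\subseteq D}\big\{r\,\mathrm{Per}_\tau(I)-|I|\big\}=r^2|W|-(1-rw)^2.$$

*The minimum is attained by the Minkowski sum of $rW$ and the square of side $1-rw$ concentric with $D$.*

*Proof.* For convex $B$ we have $\mathrm{Per}_\tau(B)=2V(B,W)$, where $V$ is the mixed area. Bilinearity of $V$ shows that the stated set has the stated value, which is nonpositive.

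For the lower bound, the approximation in Lemma 5.2 reduces us to finite unions of polygons. Adding the convex hull of a connected component does not increase $\mathrm{Per}_\tau$ and does not decrease the area. Disjoint convex components can be translated inside $D$ until two of them touch, since each contains the centre of its bounding box. Repeating these steps reduces us to a single convex set $B$, with horizontal and vertical widths $a,b\le1$.

By symmetry, $W$ contains a horizontal and a vertical segment of length $w$. So $\mathrm{Per}_\tau(B)\ge w\max\{a,b\}$. If $\min\{a,b\}\le rw$, then $r\,\mathrm{Per}_\tau(B)\ge ab\ge|B|$, and we are done.

Otherwise, let $B'$ be the axis-parallel rectangle with sides $a-rw$ and $b-rw$, and let $g=h_B-rh_W-h_{B'}$, where $h_B$ denotes the support function of $B$. The function $g$ has zero width in both coordinate directions, so $V(g,B')=0$. Since $|B'|>0$, Minkowski's inequality for differences of support functions [21] gives $V(g,g)\le0$. Expanding $V(g+h_{B'},g+h_{B'})$, we obtain

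$$|B|-r\,\mathrm{Per}_\tau(B)+r^2|W|\le(a-rw)(b-rw)\le(1-rw)^2.\qquad\blacksquare$$

## References

1. D. Aldous and P. Diaconis, The asymmetric one-dimensional constrained Ising model: rigorous results, *J. Stat. Phys.* 107 (2002).
2. L. Ambrosio, N. Fusco and D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford, 2000.
3. M. C. Bañuls and J. P. Garrahan, Using matrix product states to study the dynamical large deviations of kinetically constrained models, *Phys. Rev. Lett.* 123 (2019).
4. S. Bhamidi, A. Budhiraja and S. Ray, Large deviations for Markovian graphon processes and associated dynamical systems on networks, arXiv preprint (2025).
5. T. Bodineau, The Wulff construction in three and more dimensions, *Comm. Math. Phys.* 207 (1999).
6. T. Bodineau, V. Lecomte and C. Toninelli, Finite size scaling of the dynamical free-energy in a kinetically constrained model, *J. Stat. Phys.* 147 (2012).
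7. T. Bodineau and C. Toninelli, Activity phase transition for constrained dynamics, *Comm. Math. Phys.* 311 (2012).
8. N. Cancrini, F. Martinelli, C. Roberto and C. Toninelli, Kinetically constrained spin models, *Probab. Theory Related Fields* 140 (2008).
9. C. Casert, T. Vieijra, S. Whitelam and I. Tamblyn, Dynamical large deviations of two-dimensional kinetically constrained models using a neural-network state ansatz, *Phys. Rev. Lett.* 127 (2021).
10. R. Cerf and Á. Pisztora, On the Wulff crystal in the Ising model, *Ann. Probab.* 28 (2000).
11. S. Chatterjee and S. R. S. Varadhan, The large deviation principle for the Erdős–Rényi random graph, *European J. Combin.* 32 (2011).
12. H. Cycon, R. Froese, W. Kirsch and B. Simon, *Schrödinger Operators*, Springer, 1987.
13. A. Dembo and O. Zeitouni, *Large Deviations Techniques and Applications*, 2nd ed., Springer, 1998.
14. M. D. Donsker and S. R. S. Varadhan, Asymptotic evaluation of certain Markov process expectations for large time, I, *Comm. Pure Appl. Math.* 28 (1975).
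15. I. Fonseca and S. Müller, Relaxation of quasiconvex functionals in $BV(\Omega,\mathbb R^p)$ for integrands $f(x,u,\nabla u)$, *Arch. Rational Mech. Anal.* 123 (1993).
16. G. H. Fredrickson and H. C. Andersen, Kinetic Ising model of the glass transition, *Phys. Rev. Lett.* 53 (1984).
17. J. P. Garrahan, R. L. Jack, V. Lecomte, E. Pitard, K. van Duijvendijk and F. van Wijland, Dynamical first-order phase transition in kinetically constrained models of glasses, *Phys. Rev. Lett.* 98 (2007).
18. J. Jäckle and S. Eisinger, A hierarchically constrained kinetic Ising model, *Z. Phys. B* 84 (1991).
19. F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge, 2012.
20. T. Nemoto, R. L. Jack and V. Lecomte, Finite-size scaling of a first-order dynamical phase transition: adaptive population dynamics and an effective model, *Phys. Rev. Lett.* 118 (2017).
21. R. Schneider, *Convex Bodies: The Brunn–Minkowski Theory*, 2nd ed., Cambridge, 2014.
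22. R. H. Schonmann and S. B. Shlosman, Constrained variational problem with applications to the Ising model, *J. Stat. Phys.* 83 (1996).
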